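\documentclass[11pt, reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,amsfonts,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
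\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Rigidity of canonical actions on noncommutative tori]
{Von Neumann algebraic rigidity of canonical actions on noncommutative tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The canonical action of $\SL_2(\Z)$ on an irrational rotation algebra extends to its weak closure $\RR_\theta$, the hyperfinite II$_1$ factor. We classify the crossed products of $\RR_\theta$ by all non-amenable subgroups of $\SL_2(\Z)$, up to isomorphism and up to stable isomorphism. In particular, $\RR_\theta\rtimes\SL_2(\Z)$ determines $\pm\theta$ modulo $\Z$, as conjectured by Popa. Its outer automorphism group is $\Z_{12}$. Its fundamental group is trivial unless $\theta$ is quadratic, and is then the group of positive units of a real quadratic order. These results come from a rigidity theorem for higher dimensional noncommutative tori: for Zariski dense symplectic groups, every equivariant Morita equivalence between the weak closures is the completion of one between the $C^*$-algebras.
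\end{abstract}

\maketitle

\section{Introduction}

\noindent
A real skew symmetric $d\times d$ matrix $\Theta$ defines a {\it noncommutative $d$-torus} $\A_\Theta$, the $C^*$-algebra generated universally by unitaries $u_x$, $x\in\Z^d$, with
\begin{equation}\label{relation}
u_xu_z=\exp(\pi i\la\Theta x,z\ra)\,u_{x+z}.
\end{equation}
For $d=2$ one obtains the {\it rotation algebra} $\A_\theta$, where $\theta$ is the upper right entry of $\Theta$. The group
$$G_\Theta=\{g\in\GL_d(\Z): g^\top\Theta g=\Theta\}$$
acts on $\A_\Theta$ by $\af_g(u_x)=u_{gx}$. Following \cite{JL}, we call this action and its restrictions {\it canonical}. For an irrational rotation algebra it is the action of $\SL_2(\Z)$ introduced by Watatani \cite{Wt} and Brenken \cite{Br}.

A basic question is how much of $\Theta$ survives in a crossed product by a canonical action. For finite groups and $C^*$-algebras the tool is $K$-theory. Echterhoff, L\"uck, Phillips and Walters \cite{ELPW} proved, for irrational $\theta$ and $k=2,3,4,6$, that $\A_\theta\rtimes\Z_k$ is AF and determines $\pm\theta$ modulo $\Z$. Jeong and Lee \cite{JL} constructed canonical actions of finite cyclic groups on higher dimensional simple tori, and showed that their crossed products need not be AF. Morita equivalences between crossed products by cyclic groups are studied in \cite{BCHL, CL, CK}.

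The situation changes on passing to the weak closure $\RR_\Theta$ of a simple $\A_\Theta$ in its tracial representation. This is the hyperfinite II$_1$ factor for every $\Theta$. By the theorems of Jones \cite{Jo} and Ocneanu \cite{Oc}, the canonical action of a finite or amenable group on it does not depend on $\Theta$ up to cocycle conjugacy. Popa \cite{P1} studied the factors
$$M(\theta,\Gamma)=\RR_\theta\rtimes_\af\Gamma,\qquad \Gamma\subset\SL_2(\Z)\ \text{non-amenable},$$
known as {\it irrational rotation HT factors}. He conjectured that for fixed $\Gamma$, notably for $\Gamma=\SL_2(\Z)$, they are pairwise non-isomorphic as $\theta$ ranges over the irrational numbers in $(0,1/2)$; see the introduction of \cite{NPS}. Nicoara, Popa and Sasyk \cite{NPS} proved that each stable isomorphism class contains only countably many of them. They also proved that the actions are pairwise non-conjugate when $\Gamma$ contains a parabolic element. They left open the problem of cocycle conjugacy, and we are not aware of later progress on it.

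The purpose of this paper is to prove the conjecture, and to find all isomorphisms between amplifications of these factors.

\begin{thm}{\rm (Theorem~\ref{classification})}\label{thm 1}
Let $\theta,\theta'$ be irrational, let $\Gamma,\Gamma'$ be non-amenable subgroups of $\SL_2(\Z)$, and let $t>0$. Then $M(\theta',\Gamma')\cong M(\theta,\Gamma)^t$ if and only if there are $A$ and $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in $\GL_2(\Z)$ with $\det A=\det\gamma$ and
$$\Gamma'=A\Gamma A^{-1},\qquad \theta'=\frac{a\theta+b}{c\theta+d},\qquad t=|c\theta+d|.$$
\end{thm}

\begin{cor}{\rm (Corollaries~\ref{popa}, \ref{fundamental} and Theorem~\ref{out})}\label{cor 1}
\begin{enumerate}
\item[(1)] For irrational $\theta,\theta'\in(0,1/2)$, the factors $M(\theta,\Gamma)$ and $M(\theta',\Gamma')$ are isomorphic if and only if $\theta=\theta'$ and $\Gamma,\Gamma'$ are conjugate in $\SL_2(\Z)$.
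\item[(2)] The fundamental group of $M(\theta,\Gamma)$ is infinite cyclic if $\theta$ is quadratic, and trivial otherwise.
\item[(3)] $\Out(M(\theta,\SL_2(\Z)))\cong\Z_{12}$.
\end{enumerate}
\end{cor}

Since $\SL_2(\Z)$ is generated by its subgroups $\Z_4$ and $\Z_6$, two finite group actions which separately forget $\theta$ determine it together. It was expected in \cite{NPS} that the factors with different $\theta\in(0,1/2)$ are never stably isomorphic, and that all their fundamental groups are trivial. Theorem~\ref{thm 1} shows exactly where these two expectations fail.

The proof is not special to dimension two. Call $\Gamma\subset\GL_d(\Z)$ {\it large} if, in a suitable real basis, it is a Zariski dense subgroup of some $\Sp_{2n}(\R)$ acting on a sum of copies of $\R^{2n}$. In every even dimension there are simple tori on which large groups with the Haagerup property act canonically (Example~\ref{examples}).

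\begin{thm}{\rm (Theorem~\ref{higher})}\label{thm 2}
Let $\A_\Theta$ and $\A_{\Theta'}$ be simple, and let $\Gamma\subset G_\Theta$ and $\Gamma'\subset G_{\Theta'}$ be large groups with the Haagerup property. The factors $\RR_\Theta\rtimes\Gamma$ and $\RR_{\Theta'}\rtimes\Gamma'$ are stably isomorphic if and only if the canonical actions on $\A_\Theta$ and $\A_{\Theta'}$ are Morita equivalent through an isomorphism $\Gamma\to\Gamma'$. In that case $\Theta$ and $\Theta'$ have the same size $d$ and lie in one orbit of $\operatorname{O}(d,d\,|\,\Z)$.
\end{thm}

To compare the actions, rather than their crossed products, the Haagerup property is not needed (Theorem~\ref{C-star}). For example, the finite groups acting on $\A_\theta\otimes\A_\theta$ in \cite[Section 6]{JL} lie in $\Sp_4(\Z)$, and for the full symplectic groups we obtain the following.

\begin{thm}{\rm (Theorem~\ref{symplectic})}\label{thm 3}
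Let $n\geq2$ and let $\theta,\theta'$ be irrational. The canonical actions of $\Sp_{2n}(\Z)$ on $\RR_\theta^{\otimes n}$ and $\RR_{\theta'}^{\otimes n}$ are outer conjugate if and only if $\theta'\equiv\pm\theta$ modulo $2\Z$.
\end{thm}

The main step is Theorem~\ref{main}. It says that a bimodule preserved by three hyperbolic matrices in general position is also preserved by a continuous group of translations. The difficulty is that the hypothesis involves arbitrary unitaries of a II$_1$ factor, with no smoothness. We rescale at the first scale where the conclusion fails and pass to an ultrapower, in which these unitaries become translation invariant. A zero--one law makes the rescaled object continuous. It then satisfies commutation relations along three families of subspaces, and these force it to be linear.

Several ingredients come from earlier work. The passage from crossed products to bimodules is Popa's argument \cite{P1}, which plays relative property (T) against the Haagerup property. The absence of invariant measures on projective space is the mechanism behind relative property (T) in \cite{Bu}, and our use of the directions of large frequencies is related to the boundary arguments of \cite{Oz, BIP}. The commutation relations come from the classical Mautner argument. The ``if'' part of Theorem~\ref{thm 1} uses the Heisenberg bimodules of Connes and Rieffel \cite{Co, R1, R2}. Their equivariance under metaplectic operators was exploited for finite cyclic groups in \cite{BCHL, CL, CK}.

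Section 2 collects the preliminaries, and Section 3 contains the rigidity theorem for bimodules. In Section 4 we apply it to higher dimensional tori and prove Theorem~\ref{thm 2}. Section 5 treats tensor powers of rotation algebras and proves Theorem~\ref{thm 3}. Theorem~\ref{thm 1} and its corollaries are proved in Section 6.

\section{Preliminaries}

\noindent
We write $e(s)=\exp(2\pi i s)$, and $\check g=(g^\top)^{-1}$ for an invertible matrix $g$.

\subsection{Noncommutative tori and their weak closures}

The matrix $\Theta$ is {\it nondegenerate} if $\Theta x\notin\Z^d$ for all nonzero $x\in\Z^d$. Then $\A_\Theta$ is simple with a unique tracial state \cite{Sl}, and the $u_x$ form an orthonormal basis of $L^2(\RR_\Theta)$. From now on $\Theta$ and $\Theta'$ are nondegenerate, of sizes $d$ and $d'$, and objects attached to $\Theta'$ carry a prime.

The {\it translations} of $\RR_\Theta$ are the automorphisms $\bt_y(u_x)=e(\la x,y\ra)u_x$ for $y\in\R^d$. They satisfy
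$$\af_g\bt_y\af_g^{-1}=\bt_{\check gy},\qquad \Ad u_z=\bt_{\Theta z}.$$
Put $\ZZ_\Theta=\Z^d+\Theta\Z^d$. By nondegeneracy, each element of $\ZZ_\Theta$ has a unique expression $m+\Theta z$.

\begin{lemma}\label{inner}
\begin{enumerate}
\item[(1)] $\bt_y\af_g$ is inner on $\RR_\Theta$ if and only if $g=1$ and $y\in\ZZ_\Theta$.
\item[(2)] $\A_\Theta$ is the set of $a\in\RR_\Theta$ for which $y\mapsto\bt_y(a)$ is norm continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $wu_x=e(\la gx,y\ra)u_{gx}w$ for a unitary $w$ and all $x$. The moduli of the Fourier coefficients of $w$ are invariant under translation by $gx-x$. They are square summable, so $g=1$. If the coefficient at $z$ is nonzero, then $\Ad u_z=\bt_y$, so $y-\Theta z\in\Z^d$. The converse is clear. Part (2) follows from Fej\'er's theorem.
\end{proof}

Consequently, for $\Gamma\subset G_\Theta$, the crossed product $\RR_\Theta\rtimes\Gamma$ is a II$_1$ factor in which $\RR_\Theta$ has trivial relative commutant. Its canonical unitaries are denoted by $v_g$.

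\subsection{Bimodules}

Let $N$ and $N'$ be II$_1$ factors with separable preduals. An $N$-$N'$-bimodule of finite right dimension has the form
\begin{equation}\label{model}
H=p\,(\C^m\otimes L^2(N')),\qquad \rho:N\to pM_m(N')p,
\end{equation}
where $p$ is a projection and the unital normal homomorphism $\rho$ gives the left action. It is irreducible exactly when $\rho(N)$ has trivial relative commutant. It is {\it bifinite} if the left dimension is finite too, and {\it invertible} if $\rho$ is onto. The two dimensions of an invertible bimodule are reciprocal. There is an invertible bimodule of left dimension $t$ if and only if $N'\cong N^t$, and those of dimension one are given by isomorphisms $N\to N'$.

A pair of automorphisms $(\phi,\phi')$ {\it preserves} $H$ if it is {\it implemented} by a unitary $T$ on $H$, in the sense that
$$T(a\xi b)=\phi(a)\,T(\xi)\,\phi'(b)\qquad(a\in N,\ \xi\in H,\ b\in N').$$
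Such pairs form a group. In the model (\ref{model}), with $\phi'$ acting entrywise, the implementing unitaries are the maps $\xi\mapsto w\phi'(\xi)$, where $w\in M_m(N')$ is a unitary satisfying
\begin{equation}\label{implement}
w\,\phi'(\rho(a))\,w^*=\rho(\phi(a))\qquad(a\in N).
\end{equation}
Actions $\af$ of $\Gamma$ and $\af'$ of $\Gamma'$ are {\it outer conjugate} if there are isomorphisms $\rho:N\to N'$ and $\psi:\Gamma\to\Gamma'$ such that $\rho\af_g\rho^{-1}$ and $\af'_{\psi(g)}$ always differ by an inner automorphism. This says that all pairs $(\af_g,\af'_{\psi(g)})$ preserve the bimodule given by $\rho$. The next two facts are standard.

\begin{lemma}\label{finite twists}
Let $H$ be irreducible and bifinite. The automorphisms $\phi$ for which $(\phi,\id)$ preserves $H$ form finitely many classes modulo inner automorphisms. If $H$ is invertible, they are inner. The same holds for the right action.
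\end{lemma}

\begin{proof}
By Frobenius reciprocity, $L^2(N)$ twisted by $\phi$ is a summand of $H\otimes_{N'}\overline H$. This bimodule is bifinite, and it is $L^2(N)$ when $H$ is invertible.
\end{proof}

\begin{lemma}\label{crossed}
Let $H$ be invertible of left dimension $t$, and let $\psi:\Gamma\to\Gamma'$ be an isomorphism. If $\pi$ is a unitary representation of $\Gamma$ on $H$ such that $\pi(g)$ implements $(\af_g,\af'_{\psi(g)})$, then $N'\rtimes\Gamma'\cong(N\rtimes\Gamma)^t$.
\end{lemma}

\begin{proof}
Write $\pi(g)\xi=w_g\af'_{\psi(g)}(\xi)$. The elements $pw_gv'_{\psi(g)}$ form a unitary representation of $\Gamma$ in $pM_m(N'\rtimes\Gamma')p$ which implements $\af$ on $\rho(N)$. Together with $\rho(N)$ they generate this corner, and they are orthogonal to $\rho(N)$ for $g\ne1$. Hence the corner is $N\rtimes\Gamma$.
\end{proof}

\begin{definition}
A linear map $L:\R^d\to\R^{d'}$ is a {\it derivative} of an $\RR_\Theta$-$\RR_{\Theta'}$-bimodule $H$ if $(\bt_{L^\top y},\bt'_y)$ preserves $H$ for every $y\in\R^{d'}$.
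\end{definition}

An isomorphism of the form $u_x\mapsto\chi(x)u'_{Ax}$, with $\chi(x)\in\T$ and $A\in\GL_d(\Z)$, is called {\it monomial}. Its bimodule has derivative $A$. If $H_1,H_2$ have derivatives $L_1,L_2$, their relative tensor product has derivative $L_2L_1$. If $H$ has an invertible derivative $L$, then $\overline H$ has derivative $L^{-1}$.

\begin{lemma}\label{derivative}
Let $H$ be irreducible and bifinite, with a derivative $L$.
\begin{enumerate}
\item[(1)] $L$ is unique and surjective. If $(\af_g,\af'_h)$ preserves $H$, then $Lg=hL$.
\item[(2)] The pairs $(\bt_{L^\top y},\bt'_y)$ are implemented by a strongly continuous family $T_y$ with $T_yT_{y'}=e(\frac12\kappa(y,y'))T_{y+y'}$, where $\kappa$ is an alternating real bilinear form.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A line has uncountable image in $\R^d/\ZZ_\Theta$. By Lemmas~\ref{inner} and \ref{finite twists}, the pairs $(\bt_y,\id)$ with $y$ in a line cannot all preserve $H$, and likewise on the right. Thus $L$ is unique and $L^\top$ is injective. Conjugation by $(\af_g,\af'_h)$ shows that $hLg^{-1}$ is again a derivative.

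(2) The pairs $(y,T)$ in which $T$ implements $(\bt_{L^\top y},\bt'_y)$ form a closed subgroup of $\R^{d'}\times\mathcal U(H)$. By irreducibility and the open mapping theorem for Polish groups, it is a topological central extension of $\R^{d'}$ by $\T$. Every such extension is given by an alternating form \cite{Ba}.
\end{proof}

\subsection{Hyperbolic triples and large groups}

Let $V$ be a finite dimensional real vector space, and let $S(V)$ be its sphere of rays.

\begin{definition}
Three elements $g_1,g_2,g_3\in\GL(V)$ form a {\it hyperbolic triple} if each is diagonalizable with positive eigenvalues different from $1$, their contracting subspaces are pairwise complementary, and their expanding subspaces are pairwise complementary.
\end{definition}

Direct sums and contragredients of hyperbolic triples are hyperbolic triples.

\begin{lemma}\label{no measure}
\begin{enumerate}
\item[(1)] If $g$ is diagonalizable with positive eigenvalues, every finite $g$-invariant measure on $V$ is carried by the fixed vectors of $g$.
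\item[(2)] No nonzero finite measure on $S(V)$ is invariant under a hyperbolic triple.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g$ as in (1), the recurrent points in $V$ are the fixed vectors, and those in $S(V)$ are the rays of eigenvectors. Poincar\'e recurrence gives (1). It also shows that an invariant measure in (2) is carried by the rays of common eigenvectors of the triple. Such a vector would be contracted by two of the $g_i$ or expanded by two of them, which is impossible.
\end{proof}

Recall that $\Gamma\subset\GL_d(\Z)$ is {\it large} if there is an isomorphism $\R^d\cong(\R^{2n})^k$ under which $\Gamma$ becomes a Zariski dense subgroup of $\Sp_{2n}(\R)$ acting diagonally.

\begin{example}\label{examples}
A non-amenable subgroup $\Gamma$ of $\SL_2(\Z)$ is Zariski dense. It is virtually free, so it has the Haagerup property. For a real symmetric $k\times k$ matrix $S$, the diagonal action of $\Gamma$ on $\Z^k\otimes\Z^2$ makes it a large subgroup of $G_\Theta$, where $\Theta=S\otimes\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. This matrix is nondegenerate for generic $S$. Further examples are the Zariski dense subgroups of $\Sp_{2n}(\Z)$ acting on $\A_\theta^{\otimes n}$.
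\end{example}

\begin{lemma}\label{triples exist}
Let $\Gamma,\Gamma'$ be large, and let $\Lambda\subset\Gamma\times\Gamma'$ be a subgroup projecting onto both factors. There are $(g_i,h_i)\in\Lambda$, $i=1,2,3$, such that $(g_i)$ and $(h_i)$ are hyperbolic triples.
\end{lemma}

\begin{proof}
Let $\mathbf G$ be the identity component of the Zariski closure of $\Lambda$ in $\Sp_{2n}\times\Sp_{2n'}$, and put $\Lambda_0=\Lambda\cap\mathbf G$. The group $\mathbf G$ maps onto both factors, so it is semisimple. A Zariski dense subgroup of a connected semisimple real algebraic group contains an $\R$-regular element \cite{BL, Pr}. Let $(g,h)\in\Lambda_0$ be one. Then $g$ and $h$ are $\R$-regular in their symplectic groups, so each has real eigenvalues of pairwise distinct moduli. After squaring, these eigenvalues are positive and different from $1$.

The contracting and expanding subspaces of $g$ and $h$ in the standard representations are four Lagrangians. The elements of $\mathbf G$ which move each of them to a complement of itself form a nonempty Zariski open set $O$. Choose $\gamma_2\in\Lambda_0\cap O$ and $\gamma_3\in\Lambda_0\cap O\cap\gamma_2O$. Then $(g,h)$ and its conjugates by $\gamma_2$ and $\gamma_3$ are as required.
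\end{proof}

\subsection{Relative property (T) and intertwining}

The following two theorems are used only in Proposition~\ref{from factors}.

\begin{thm}{\rm (\cite{Bu}, see also \cite{CT})}\label{burger}
Suppose that $\Gamma\subset\SL_d(\Z)$ preserves no probability measure on the projective space of the dual of $\R^d$. Then any sequence of positive definite functions on $\Z^d\rtimes\Gamma$ which converges pointwise to $1$ converges uniformly on $\Z^d$.
\end{thm}

By Lemmas~\ref{no measure} and \ref{triples exist}, this applies to every large group.

\begin{thm}{\rm (\cite[Section 2]{P2}, \cite[Theorem F.12]{BO})}\label{intertwining}
Let $M'=N'\rtimes\Gamma'$, and let $\mathcal U$ be a group of unitaries of $pM_m(M')p$ generating a von Neumann algebra $B$. Write $b=\sum_hb_hv'_h$ with $b_h\in M_m(N')$. If $\inf_{b\in\mathcal U}\sum_{h\in F}\|b_h\|_2^2>0$ for some finite set $F\subset\Gamma'$, then $p(\C^m\otimes L^2(M'))$ contains a nonzero $B$-$N'$-subbimodule of finite right dimension.
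\end{thm}

\section{Bimodules preserved by hyperbolic triples}

\noindent
This section is devoted to the following theorem.

\begin{thm}\label{main}
Let $(g_i)$ be a hyperbolic triple in $G_\Theta$ and $(h_i)$ a hyperbolic triple in $G_{\Theta'}$. Every irreducible bifinite $\RR_\Theta$-$\RR_{\Theta'}$-bimodule which is preserved by the three pairs $(\af_{g_i},\af'_{h_i})$ has a derivative.
\end{thm}

Write the bimodule as in (\ref{model}). Put $P=M_m(\RR_{\Theta'})$, with its trace scaled so that $\tau(p)=1$. Choose unitaries $w_i\in P$ satisfying (\ref{implement}) for the three pairs. Let
$$\LL=\{L\in\Hom(\R^d,\R^{d'}): Lg_i=h_iL\ \text{ for }i=1,2,3\}.$$
For $L\in\LL$, $y\in\R^{d'}$ and $x\in\Z^d$, define
\begin{align*}
\delta_L(y,x)&=\|\bt'_y(\rho(u_x))-e(\la Lx,y\ra)\rho(u_x)\|_2,\\
\Delta_L(r,n)&=\sup\{\delta_L(y,x):|y|\le r,\ |x|\le n\}.
\end{align*}
The theorem will follow from an estimate which is uniform in $n$.

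\begin{prop}\label{uniform}
There is $r>0$ such that for every $n$ some $L\in\LL$ satisfies $\Delta_L(r,n)<1/10$.
\end{prop}

\subsection{Directions of large frequencies}

Let $\widetilde P=P\,\overline\otimes\,L(\Z^d)$, and let $z_x$ be the canonical unitaries of the group von Neumann algebra $L(\Z^d)$. The second tensor factor serves to absorb the phases in $\delta_L$. We identify $P$ with $P\otimes1$. Let $\tilde\af_i$ be the automorphism $b\otimes z_x\mapsto\af'_{h_i}(b)\otimes z_{g_ix}$, and put
$$\sigma_i=\Ad w_i\circ\tilde\af_i,\qquad \tilde u_x=\rho(u_x)\otimes z_x.$$
Then $\sigma_i(\tilde u_x)=\tilde u_{g_ix}$. Fix a free ultrafilter $\omega$ on $\mathbb N$, and let $\NN=\widetilde P^{\,\omega}$ be the tracial ultrapower. We also write $\sigma_i$ for the induced automorphism of $\NN$ and the induced unitary on $L^2(\NN)$.

The algebra $\widetilde P$ is graded by $\Z^{d'}\oplus\Z^d$, with homogeneous components $M_m(\C)\otimes u'_\xi\otimes z_x$. A {\it frequency system} consists of a Euclidean space $W$, a hyperbolic triple $(\lambda_i)$ in $\GL(W)$, and homomorphisms $\eta_k:\Z^{d'}\oplus\Z^d\to W$, $k\in\mathbb N$, such that
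$$\eta_k(h_i\xi,g_ix)=\lambda_i\eta_k(\xi,x),\qquad \sup_k|\eta_k(\xi,0)|<\infty\ \text{ for each }\xi .$$
For a bounded function $f$ on $W$, let $f(\eta_k)$ be the operator on $L^2(\widetilde P)$ which multiplies the component of degree $\nu$ by $f(\eta_k(\nu))$. An element of $\NN$ has {\it width at most $K$} if it has a bounded representing sequence $(b_k)$ in which $b_k$ has only components of degrees $\nu$ with $|\eta_k(\nu)|\le K$. The elements of finite width form a $*$-algebra $Q_0$. Let $Q$ be its weak closure. Then $Q$ contains $P$, and $\sigma_i(Q)=Q$.

Fix an even integrable function $\varphi\ge0$ on $W$, of integral one, whose Fourier transform $\hat\varphi$ is supported in the unit ball. For $s>0$ the operator
\begin{equation}\label{smoothing}
\hat\varphi(\eta_k/s)=\int_W\varphi(y)\,e(\la\eta_k,y/s\ra)\,dy
\end{equation}
is an average of trace preserving automorphisms of $\widetilde P$. These operators therefore define a map $F_s:\NN\to Q_0$.

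Let $E_Q$ be the trace preserving conditional expectation onto $Q$. Let $\la\NN,e_Q\ra$ be the basic construction, that is, the commutant of the right action of $Q$ on $L^2(\NN)$. Its trace satisfies $\Tr(be_Qb')=\tau(bb')$, and is invariant under conjugation by the $\sigma_i$.

\begin{lemma}\label{directions}
For every frequency system the following hold.
\begin{enumerate}
\item[(1)] An element of $\NN$ fixed by $\sigma_1,\sigma_2,\sigma_3$ belongs to $Q$.
\item[(2)] If $a\in\la\NN,e_Q\ra$ is positive, has finite trace, and commutes with $\sigma_1,\sigma_2,\sigma_3$, then $a=qe_Q$ for some $q\in Q$ fixed by the $\sigma_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta=(\zeta_k)\in\NN$ with $E_Q(\zeta)=0$. Then $\|F_s\zeta\|_2^2=\la F_sF_s\zeta,\zeta\ra=0$ for every $s$. Since $\hat\varphi$ is continuous and $\hat\varphi(0)=1$, this gives
\begin{equation}\label{escape}
\lim_\omega\|1_{\{|\cdot|\le K\}}(\eta_k)\zeta_k\|_2=0\qquad\text{for every }K.
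\end{equation}
Regard $f\in C(S(W))$ as a function on $W$ which is constant on rays and vanishes at $0$. Define $\Pi(f)$ to be zero on $L^2(Q)$, and on its orthogonal complement by
$$\la\Pi(f)\zeta,\zeta'\ra=\lim_\omega\la f(\eta_k)\zeta_k,\zeta'_k\ra\qquad(\zeta,\zeta'\in\ker E_Q).$$
The map $\Pi$ is positive, and $\Pi(1)=1-e_Q$ by (\ref{escape}).

We claim that $\Pi(f)$ commutes with the left and right actions of $Q$. We may take $f$ real and consider $q=(q_k)$ of width at most $K$. Let $\ep>0$, and put $f_R(v)=f(v)\min(1,|v|/R)$. Since $f_R(v)=f_1(v/R)$ and $f_1$ is uniformly continuous, we can choose $R$ so that
$$|f_R(v)-f_R(v')|\le\ep\quad\text{whenever }|v-v'|\le K.$$
By (\ref{escape}), replacing $f$ by $f_R$ does not change the limit defining $\Pi(f)$. Let $N_k$ be the operator $\lfloor f_R/\ep\rfloor(\eta_k)$, which has integer eigenvalues. Left or right multiplication by $q_k$ maps the $j$-eigenspace of $N_k$ into the sum of the eigenspaces for $j-1$, $j$ and $j+1$. Each of its three block diagonals has norm at most $\|q_k\|$, so $\|[N_k,q_k]\|\le2\|q_k\|$. Since $\|f_R(\eta_k)-\ep N_k\|\le\ep$, we get $\|[f_R(\eta_k),q_k]\|\le4\ep\|q_k\|$. As $\ep$ is arbitrary, the claim follows.

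In particular $\Pi(f)\in\la\NN,e_Q\ra$. Conjugation by $\tilde\af_i$ carries $\Pi(f)$ to $\Pi(f\circ\lambda_i^{-1})$. Since $w_i\in Q$, the claim shows that conjugation by $\sigma_i$ does the same.

If $b\in\NN$ is fixed by the $\sigma_i$, so is $\zeta=b-E_Q(b)$. Then $f\mapsto\la\Pi(f)\zeta,\zeta\ra$ is a finite measure on $S(W)$ invariant under the $\lambda_i$. It vanishes by Lemma~\ref{no measure}, so $\zeta=0$. This proves (1). For (2), the measure $f\mapsto\Tr(a\Pi(f))$ vanishes for the same reason. Thus $\Tr(a(1-e_Q))=0$, and $a\in e_Q\la\NN,e_Q\ra e_Q=Qe_Q$. The element $q$ is unique, hence fixed by the $\sigma_i$.
\end{proof}

\begin{lemma}\label{ergodic}
If $b\in p\NN p$ is fixed by the $\sigma_i$ and commutes with $\tilde u_x$ for all $x\in\Z^d$, then $b\in\C p$.
\end{lemma}

\begin{proof}
Use the frequency system in which $W=\R^{d'}\oplus\R^d$ and every $\eta_k$ is the inclusion. A sequence of finite width lies in a fixed finite dimensional space, so $Q=\widetilde P$. By Lemma~\ref{directions}(1), $b=\sum_xb_x\otimes z_x\in\widetilde P$. We have $\|b_{g_1x}\|_2=\|b_x\|_2$, and every nonzero $x$ has an infinite orbit under $g_1$. Hence $b\in pPp$. It commutes with $\rho(\RR_\Theta)$, so it is scalar by irreducibility.
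\end{proof}

\subsection{Rescaling and a zero--one law}

A {\it rescaling} is a sequence $(r_k,n_k,L_k)$ with $0<r_k\le1\le n_k$ and $L_k\in\LL$, such that $\lim_\omega r_k=0$ and $\lim_\omega n_k=\infty$. Its {\it defect} is $\lim_\omega\Delta_{L_k}(r_k,n_k)$. It determines the frequency system
$$W=\R^{d'},\qquad\lambda_i=h_i,\qquad\eta_k(\xi,x)=r_k(\xi-L_kx).$$
Let $X$ be the group of sequences $x=(x_k)$ in $\Z^d$ with $x_k/n_k$ bounded, and let $Y$ be the group of bounded sequences in $\R^{d'}$. Put
$$\bar x=\lim_\omega x_k/n_k\in\R^d,\qquad\bar y=\lim_\omega y_k\in\R^{d'}.$$
Both maps are surjective homomorphisms.

For $x\in X$ let $U_x=(\tilde u_{x_k})$. These are unitaries of $p\NN p$ with $U_x^*=U_{-x}$ and $U_xU_{x'}\in\T U_{x+x'}$. For $y\in Y$ let $B_y$ be the automorphism of $\NN$ given by the sequence $e(\la\eta_k,y_k\ra)$. Then $B$ is an action of $Y$. It fixes $P$ pointwise, because $r_ky_k\to0$ along $\omega$. In particular it fixes $p$ and the $w_i$, and therefore
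\begin{equation}\label{covariance}
\sigma_i(U_x)=U_{g_ix},\qquad\sigma_iB_y\sigma_i^{-1}=B_{\check h_iy}.
\end{equation}
Consider
$$\delta(y,x)=\|B_y(U_x)-U_x\|_2=\lim_\omega\delta_{L_k}(r_ky_k,x_k).$$
This function is even and subadditive in each variable, and by (\ref{covariance}),
\begin{equation}\label{invariance}
\delta(\check h_iy,g_ix)=\delta(y,x).
\end{equation}
Let $V_i\subset\R^d$ be the contracting subspace of $g_i$, and $V'_i\subset\R^{d'}$ that of $\check h_i$. The $V_i$ are pairwise complementary, and so are the $V'_i$.

\begin{lemma}\label{spreading}
Suppose that a rescaling has defect at most $\ep$. For every $K$ there is $\kappa>0$ such that
$$\lim_\omega\Delta_{L_k}(Kr_k,\kappa n_k)\le2\ep,\qquad\lim_\omega\Delta_{L_k}(\kappa r_k,Kn_k)\le2\ep.$$
\end{lemma}

\begin{proof}
We know that $\delta(y,x)\le\ep$ if $|\bar y|<1$ and $|\bar x|<1$. Any $y\in Y$ is a sum $y^1+y^2$ with $\bar y^i\in V'_i$. There is $j$, depending only on $K$, such that $|\check h_i^j\bar y^i|<1$ whenever $|\bar y|\le K$. Choose $\kappa$ so that $g_1^j$ and $g_2^j$ map the closed ball of radius $\kappa$ into the open unit ball. If $|\bar y|\le K$ and $|\bar x|\le\kappa$, then (\ref{invariance}) gives
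$$\delta(y,x)\le\delta(\check h_1^jy^1,g_1^jx)+\delta(\check h_2^jy^2,g_2^jx)\le2\ep.$$
Applying this to sequences at which the suprema are attained yields the first inequality. The second is proved in the same way, by decomposing $x$ along $V_1\oplus V_2$.
\end{proof}

The next lemma improves a small defect to an exact identity.

\begin{lemma}\label{zero-one}
If a rescaling has defect less than $1/2$, then $\delta(y,x)=0$ whenever $\bar y=0$.
\end{lemma}

\begin{proof}
Let $\ep$ be the defect, and let $Q$ be the algebra of the associated frequency system. Given $x\in X$, take $\kappa$ from Lemma~\ref{spreading} with $K\ge\sup_k|x_k|/n_k$. By (\ref{smoothing}),
$$\|F_s(U_x)-U_x\|_2\le\lim_\omega\int\varphi(y)\,\delta_{L_k}(r_ky/s,x_k)\,dy\le2\ep+2\int_{|y|>\kappa s}\varphi(y)\,dy.$$
Letting $s\to\infty$, we find $\|U_x-E_Q(U_x)\|_2\le2\ep$. Therefore
$$\Tr(e_QU_xe_QU_x^*)=\|E_Q(U_x)\|_2^2\ge1-4\ep^2>0\qquad(x\in X).$$

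Let $a$ be the element of least norm in the closed convex hull of $\{U_xe_QU_x^*:x\in X\}$ in $L^2(\la\NN,e_Q\ra,\Tr)$. It is a positive contraction with $a=pap$ and $\Tr(a)\le1$. It is nonzero, since $\Tr(e_Qa)\ge1-4\ep^2$. Conjugation by $U_x$ or $\sigma_i$ maps the hull isometrically onto itself, so $a$ commutes with all $U_x$ and $\sigma_i$. By Lemma~\ref{directions}(2), $a=qe_Q$ for a nonzero positive $q\in pQp$ fixed by the $\sigma_i$.

Applying the identity $U_xqe_Q=qe_QU_x$ to the vector $1$ gives
$$U_xq=qE_Q(U_x)\in Q.$$
Hence $U_xq=E_Q(U_xq)=E_Q(U_x)q$. Replacing $x$ by $-x$ and taking adjoints, we get $qU_x=qE_Q(U_x)=U_xq$. The group $X$ contains the constant sequences, so Lemma~\ref{ergodic} shows that $q$ is a nonzero multiple of $p$. Thus $U_x\in Q$ for all $x\in X$.

Finally, an element $b$ of width at most $K$ satisfies $\|B_y(b)-b\|_2\le2\pi K|\bar y|\,\|b\|_2$. So $B_y$ fixes $Q$ pointwise when $\bar y=0$.
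\end{proof}

\begin{lemma}\label{continuity}
Suppose that a rescaling has defect at most $1/10$. Then $\delta(y,x)$ depends only on $(\bar y,\bar x)$. It tends to $0$ when one of $\bar y,\bar x$ tends to $0$ and the other stays bounded.
\end{lemma}

\begin{proof}
We know that $\delta(y,x)=0$ if $\bar y=0$. Suppose instead that $\bar x=0$. Put $m_k=\max(|x_k|,\sqrt{n_k})$, so that $\lim_\omega m_k/n_k=0$. By Lemma~\ref{spreading},
$$\lim_\omega\Delta_{L_k}(Kr_k,m_k)\le1/5\qquad\text{for every }K.$$
Let $K_k$ be the largest positive integer $K\le r_k^{-1/2}$ with $\Delta_{L_k}(Kr_k,m_k)\le3/10$, or $K_k=1$ if there is none. Then $\lim_\omega K_k=\infty$, and $(K_kr_k,m_k,L_k)$ is a rescaling of defect at most $3/10$. Apply Lemma~\ref{zero-one} to this rescaling and the sequences $(y_k/K_k)$ and $(x_k)$. It gives $\lim_\omega\delta_{L_k}(r_ky_k,x_k)=0$, that is, $\delta(y,x)=0$. By subadditivity, $\delta$ depends only on $(\bar y,\bar x)$.

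Now suppose that $\delta(y^j,x^j)>c>0$ for all $j$, with $|\bar y^j|<1/j$ and $|\bar x^j|<K$. Let $j(k)$ be the largest $j\le k$ such that
$$\delta_{L_k}(r_ky^j_k,x^j_k)>c,\qquad|y^j_k|<1/j,\qquad|x^j_k|<Kn_k.$$
Put $(y_k,x_k)=(y_k^{j(k)},x_k^{j(k)})$, or $(0,0)$ if there is no such $j$. Then $\lim_\omega j(k)=\infty$. So $\bar y=0$ and $\delta(y,x)\ge c$, a contradiction. The case in which $\bar x^j\to0$ is identical.
\end{proof}

\subsection{Linearity of the limit}

\begin{lemma}\label{linear}
If a rescaling has defect at most $1/10$, there is $L_\infty\in\LL$ such that
$$B_y(U_x)=e(\la L_\infty\bar x,\bar y\ra)\,U_x\qquad(y\in Y,\ x\in X).$$
\end{lemma}

\begin{proof}
Consider the unitaries $c(y,x)=U_x^*B_y(U_x)$ of $p\NN p$. They satisfy
\begin{equation}\label{cocycle}
\begin{aligned}
c(y+y',x)&=c(y,x)\,B_y(c(y',x)),\\
c(y,x+x')&=U_{x'}^*\,c(y,x)\,U_{x'}\,c(y,x').
\end{aligned}
\end{equation}
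By Lemma~\ref{continuity}, $c(y,x)$ depends only on $(\bar y,\bar x)$, and is $\|\cdot\|_2$-continuous in each of these variables. We write $x\in V_i$ for $\bar x\in V_i$, and similarly for $y$. If $x\in V_i$ and $y\in V'_i$, then (\ref{invariance}) and Lemma~\ref{continuity} give $\delta(y,x)=\lim_j\delta(\check h_i^jy,g_i^jx)=0$. Thus
\begin{equation}\label{mautner}
B_y(U_x)=U_x\qquad(x\in V_i,\ y\in V'_i).
\end{equation}

Fix $x_1\in V_1$ and $y\in Y$. Write $y=y_1+y_2=y_1'+y_3$ with $y_1,y_1'\in V'_1$, $y_2\in V'_2$ and $y_3\in V'_3$. By (\ref{mautner}),
$$c(y,x_1)=c(y_2,x_1)=c(y_3,x_1).$$
We show that this element is fixed by $B$ and commutes with $U$.

Choose $x_2\in V_2$ with $x_1+x_2\in V_3$. By (\ref{mautner}), $B_{y_3}$ fixes $U_{x_1}U_{x_2}$. Hence
$$U_{x_1}^*B_{y_3}(U_{x_1})=U_{x_2}B_{y_3}(U_{x_2})^*.$$
The left side is fixed by the $B_{y'}$ with $y'\in V'_1$, and the right side by those with $y'\in V'_2$. So $c(y,x_1)$ is fixed by $B$.

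Next, if $B_{y'}$ fixes $U_{x'}$, then conjugation by $U_{x'}$ multiplies $U_x$ and $B_{y'}(U_x)$ by the same scalar, so $U_{x'}$ commutes with $c(y',x)$. Taking $y'=y_2$ and $y'=y_3$, we see that $c(y,x_1)$ commutes with $U_{x'}$ for $x'\in V_2$ and for $x'\in V_3$. It therefore commutes with every $U_{x'}$.

The same argument applies with $V_2$ in place of $V_1$. By (\ref{cocycle}), every $c(y,x)$ is then fixed by $B$ and commutes with $U$, and $c$ is multiplicative in each variable. Expanding $c(y+y',x+x')$ in the two possible orders shows that the values of $c$ commute.

Regard $c$ as a function on $\R^{d'}\times\R^d$. We have $c(sy,x)=c(y,sx)$ for rational $s$, and by continuity for real $s$. Apply Stone's theorem to the commuting one-parameter groups $s\mapsto c(sy,x)$, with $y$ and $x$ running through bases. It gives a unique projection valued measure $\mathsf P$ on $\Hom(\R^d,\R^{d'})$, with values in $p\NN p$, such that
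$$c(y,x)=\int e(\la Lx,y\ra)\,d\mathsf P(L).$$
By (\ref{covariance}), $\sigma_i(c(y,x))=c(\check h_iy,g_ix)$. So the probability measure $\tau\circ\mathsf P$ is invariant under the maps $L\mapsto h_i^{-1}Lg_i$. These maps are diagonalizable with positive eigenvalues. By Lemma~\ref{no measure}(1), $\mathsf P$ is carried by $\LL$. It follows that each $c(y,x)$ is fixed by the $\sigma_i$, and so is scalar by Lemma~\ref{ergodic}. Hence $\mathsf P$ is concentrated at a single point $L_\infty\in\LL$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{uniform}]
Suppose that the proposition fails. Put $r_k=1/k$ and $D_k(n)=\inf_{L\in\LL}\Delta_L(r_k,n)$. For each $k$ this is nondecreasing in $n$, and is at least $1/10$ for large $n$. For fixed $n$ we have $D_k(n)\le\Delta_0(r_k,n)\to0$. So, after discarding finitely many $k$, there is a largest integer $n_k\ge1$ with $D_k(n_k)<1/10$, and $n_k\to\infty$.

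Choose $L_k\in\LL$ with $\Delta_{L_k}(r_k,n_k)<1/10$, and let $L_\infty$ be given by Lemma~\ref{linear}. Put
$$L'_k=L_k+(r_kn_k)^{-1}L_\infty\in\LL.$$
The lemma says that $\lim_\omega\delta_{L'_k}(r_ky_k,x_k)=0$ for all $y\in Y$ and $x\in X$. Hence $\lim_\omega\Delta_{L'_k}(r_k,2n_k)=0$. This contradicts $D_k(2n_k)\ge1/10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $r$ from Proposition~\ref{uniform}, and $L^{(n)}\in\LL$ with $\Delta_{L^{(n)}}(r,n)<1/10$. For a standard basis vector $x$ and all $|y|\le r$,
$$|e(\la(L^{(n)}-L^{(1)})x,y\ra)-1|<1/5.$$
This forces $|(L^{(n)}-L^{(1)})x|<1/(2r)$. So the sequence $L^{(n)}$ has a limit point $L$, and
$$\delta_L(y,x)\le1/10\qquad(|y|\le r,\ x\in\Z^d).$$

Fix $y$ with $|y|\le r$. The elements $e(-\la Lx,y\ra)\,\bt'_y(\rho(u_x))\,\rho(u_x)^*$ lie within $1/10$ of $p$ in $\|\cdot\|_2$. The element $w\in\bt'_y(p)Pp$ of least $\|\cdot\|_2$-norm in their closed convex hull is therefore nonzero. By its uniqueness,
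$$\bt'_y(\rho(u_x))\,w=e(\la Lx,y\ra)\,w\,\rho(u_x)=w\,\rho(\bt_{L^\top y}(u_x))\qquad(x\in\Z^d).$$
Irreducibility shows that $w^*w\in\C p$ and $ww^*\in\C\bt'_y(p)$. Normalizing $w^*$ and extending it to a unitary, we obtain (\ref{implement}) for the pair $(\bt_{L^\top y},\bt'_y)$. The vectors $y$ for which this pair preserves the bimodule thus form a group containing a ball. Hence $L$ is a derivative.
\end{proof}

\section{Large groups acting on higher dimensional simple tori}

\noindent
In this section $\Gamma\subset G_\Theta$ and $\Gamma'\subset G_{\Theta'}$ are large.

\begin{lemma}\label{graph}
Let $H$ be an irreducible bifinite $\RR_\Theta$-$\RR_{\Theta'}$-bimodule, and let $\Lambda$ be the group of $(g,h)\in\Gamma\times\Gamma'$ such that $(\af_g,\af'_h)$ preserves $H$. Suppose that $\Lambda$ projects onto $\Gamma$ and onto $\Gamma'$. Then $d=d'$, the bimodule $H$ has an invertible derivative $L$, and $\Lambda=\{(g,LgL^{-1}):g\in\Gamma\}$.
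\end{lemma}

\begin{proof}
By Lemma~\ref{triples exist} and Theorem~\ref{main}, both $H$ and $\overline H$ have derivatives. These are surjective by Lemma~\ref{derivative}(1), so $d=d'$ and $L$ is invertible. The same lemma gives $h=LgL^{-1}$ for $(g,h)\in\Lambda$.
\end{proof}

The group $\operatorname{O}(d,d\,|\,\Z)$ consists of the automorphisms of $\Z^d\oplus\Z^d$ preserving the quadratic form $(m,z)\mapsto\la m,z\ra$. It acts partially on skew symmetric matrices by fractional linear transformations, as in Rieffel and Schwarz \cite{RS}.

\begin{thm}\label{C-star}
Let $\psi:\Gamma\to\Gamma'$ be an isomorphism, and let $H$ be an invertible $\RR_\Theta$-$\RR_{\Theta'}$-bimodule preserved by all pairs $(\af_g,\af'_{\psi(g)})$. Then $d=d'$, and $H$ has an invertible derivative $L$ with $\psi(g)=LgL^{-1}$. Moreover:
\begin{enumerate}
\item[(1)] $L^\top\ZZ_{\Theta'}=\ZZ_\Theta$.
\item[(2)] $\Theta=(A\Theta'+B)(C\Theta'+D)^{-1}$ for some $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\operatorname{O}(d,d\,|\,\Z)$.
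\item[(3)] $H$ contains a dense $\A_\Theta$-$\A_{\Theta'}$-imprimitivity bimodule which is invariant under every unitary implementing a pair $(\af_g,\af'_{\psi(g)})$.
\end{enumerate}
\end{thm}

\begin{proof}
The first assertion is Lemma~\ref{graph}. Let $T_y$ be as in Lemma~\ref{derivative}(2).

(1) Pairs of inner automorphisms preserve $H$. By Lemma~\ref{finite twists}, $\bt_{L^\top y}$ is therefore inner exactly when $\bt'_y$ is. Now use Lemma~\ref{inner}.

(2) By (1), the equation $L^\top(m'+\Theta'z')=m+\Theta z$ defines an automorphism $(m',z')\mapsto(m,z)$ of $\Z^d\oplus\Z^d$. Put $y=m'+\Theta'z'$. The unitary $S\xi=u_z\,\xi\,u_{z'}'^{\,*}$ implements $(\bt_{L^\top y},\bt'_y)$, so it is a multiple of $T_y$. In particular it commutes with $T_{sy}$ for all real $s$. On the other hand,
$$T_{sy}ST_{sy}^*=e\big(s\la z,L^\top y\ra-s\la z',y\ra\big)S=e\big(s\la z,m\ra-s\la z',m'\ra\big)S.$$
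Thus $\la m,z\ra=\la m',z'\ra$, and our automorphism lies in $\operatorname{O}(d,d\,|\,\Z)$. Write it as $\left(\begin{smallmatrix}A&-B\\-C&D\end{smallmatrix}\right)$; then $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ lies in this group too. The real linear extension of the automorphism maps the subspace $\{m'+\Theta'z'=0\}$ onto $\{m+\Theta z=0\}$. This says that $C\Theta'+D$ is invertible and $\Theta(C\Theta'+D)=A\Theta'+B$.

(3) In the model (\ref{model}), let $H_b=p(\C^m\otimes\RR_{\Theta'})$, with the operator norm and the inner products $\rho^{-1}(\xi\eta^*)$ and $\xi^*\eta$. By (\ref{implement}), $T_y$ acts isometrically on $H_b$, and it transforms these inner products by $\bt_{L^\top y}$ and $\bt'_y$. Let $\mathcal E$ be the closed subspace of those $\xi\in H_b$ for which $y\mapsto T_y\xi$ is norm continuous. By Lemma~\ref{inner}(2), it is an $\A_\Theta$-$\A_{\Theta'}$-bimodule whose inner products take values in these algebras. It contains $\int f(y)T_y\xi\,dy$ for all $f\in C_c(\R^d)$ and $\xi\in H_b$, so it is dense in $H$. Both inner products are full, because the two $C^*$-algebras are simple.

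If $S$ implements $(\af_g,\af'_h)$ with $h=\psi(g)$, then $S$ is isometric on $H_b$. Also $ST_yS^*=\chi(y)T_{\check hy}$ for a continuous scalar function $\chi$. Hence $S\mathcal E=\mathcal E$.
\end{proof}

We now pass from crossed products to bimodules. The first step below is Popa's argument from \cite{P1}. The later steps allow for finite normal subgroups, such as the center of $\SL_2(\Z)$.

\begin{prop}\label{from factors}
Suppose that $\Gamma$ and $\Gamma'$ have the Haagerup property. Put $M=\RR_\Theta\rtimes\Gamma$ and $M'=\RR_{\Theta'}\rtimes\Gamma'$, and let $\HH$ be an invertible $M$-$M'$-bimodule of left dimension $t$. Then $\HH$ contains an irreducible $\RR_\Theta$-$\RR_{\Theta'}$-subbimodule. Every such subbimodule $H$ is invertible of left dimension $t$. It has an invertible derivative $L$ with $L\Gamma L^{-1}=\Gamma'$, and
$$v_gH=Hv'_{LgL^{-1}}\qquad(g\in\Gamma).$$
\end{prop}

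\begin{proof}
Write $\HH=p(\C^m\otimes L^2(M'))$, with left action $\Phi:M\to pM_m(M')p$ and $\tau(p)=1$. Choose normalized positive definite functions $\varphi_j\in c_0(\Gamma')$ converging pointwise to $1$. Let $\Psi_j$ be the associated completely positive multipliers of $M_m(M')$. The functions
$$f_j(x,g)=\tau\big(\Psi_j(\Phi(u_xv_g))\,\Phi(u_xv_g)^*\big)$$
on $\Z^d\rtimes\Gamma$ are positive definite, being coefficients of the conjugation action on the bimodule of $\Psi_j$. They converge pointwise to $1$. By Theorem~\ref{burger}, there is $j$ with
$$\Big|\sum_h\varphi_j(h)\,\|\Phi(u_x)_h\|_2^2\Big|=|f_j(x,1)|\ge1/2\qquad(x\in\Z^d).$$
For the finite set $F=\{h:|\varphi_j(h)|\ge1/4\}$, this gives $\sum_{h\in F}\|\Phi(u_x)_h\|_2^2\ge1/4$. By Theorem~\ref{intertwining}, $\HH$ contains a nonzero $\RR_\Theta$-$\RR_{\Theta'}$-subbimodule $H_1$ of finite right dimension. By symmetry it contains one, $H_2$, of finite left dimension.

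The relative commutant of $\RR_\Theta$ in $M$ is trivial, so $\HH$ is irreducible as an $\RR_\Theta$-$M'$-bimodule. Hence $\HH$ is spanned by the right translates $Kv'_h$ of any nonzero $\RR_\Theta$-$\RR_{\Theta'}$-subbimodule $K$. Likewise it is spanned by the left translates $v_gK$. In particular, some $H_1v'_h$ is not orthogonal to $H_2$. Polar decomposition of the projection between them gives a nonzero bifinite subbimodule, and hence an irreducible one. Its translates span $\HH$, so every irreducible subbimodule $H$ is isomorphic to one of them and is bifinite.

For each $g\in\Gamma$, the irreducible bimodule $v_gH$ is not orthogonal to some $Hv'_h$, so these two are isomorphic. This means that $(\af_g,\af'_h)$ preserves $H$. Similarly, every $h\in\Gamma'$ occurs in such a pair. Lemma~\ref{graph} now gives the derivative $L$, and shows that $v_gH\cong Hv'_h$ only for $h=LgL^{-1}$. It follows that the translates on either side are pairwise non-isomorphic, hence orthogonal. Thus
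$$\HH=\bigoplus_gv_gH=\bigoplus_hHv'_h,\qquad v_gH=Hv'_{LgL^{-1}}.$$

The first decomposition shows that the compression of $b\in M$ to $H$ is $E_{\RR_\Theta}(b)$, and that $\HH\cong L^2(M)\otimes_{\RR_\Theta}H$ as a left module. So $H$ has left dimension $t$. By the second decomposition, an operator on $H$ commuting with $\RR_{\Theta'}$ extends to an operator on $\HH$ commuting with $M'$. This extension is given by some $b\in M$, so the original operator is $E_{\RR_\Theta}(b)$. Hence $H$ is invertible.
\end{proof}

The canonical actions on $\A_\Theta$ and $\A_{\Theta'}$ are {\it Morita equivalent through} an isomorphism $\psi:\Gamma\to\Gamma'$ if some $\A_\Theta$-$\A_{\Theta'}$-imprimitivity bimodule carries an action of $\Gamma$ compatible with $\af$ and $\af'\circ\psi$.

\begin{thm}\label{higher}
Suppose that the large groups $\Gamma$ and $\Gamma'$ have the Haagerup property. Then $\RR_\Theta\rtimes\Gamma$ and $\RR_{\Theta'}\rtimes\Gamma'$ are stably isomorphic if and only if the canonical actions on $\A_\Theta$ and $\A_{\Theta'}$ are Morita equivalent through an isomorphism $\Gamma\to\Gamma'$. In that case $d=d'$, and $\Theta,\Theta'$ lie in one orbit of $\operatorname{O}(d,d\,|\,\Z)$.
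\end{thm}

\begin{proof}
Given a stable isomorphism, take $H$ and $L$ from Proposition~\ref{from factors}, and put $\psi(g)=LgL^{-1}$. Then $\xi\mapsto v_g\,\xi\,v_{\psi(g)}'^{\,*}$ is a unitary representation of $\Gamma$ on $H$ implementing the pairs $(\af_g,\af'_{\psi(g)})$. Theorem~\ref{C-star} gives the Morita equivalence and the last assertion.

Conversely, the traces of $\A_\Theta$ and $\A_{\Theta'}$ are unique. So an equivariant imprimitivity bimodule completes to an invertible $\RR_\Theta$-$\RR_{\Theta'}$-bimodule to which Lemma~\ref{crossed} applies.
\end{proof}

\section{Canonical actions on tensor powers of rotation algebras}

\noindent
Let $J$ be the direct sum of $n$ copies of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For irrational $\theta$ we have
$$\RR_{\theta J}=\RR_\theta^{\otimes n},\qquad G_{\theta J}=\Sp_{2n}(\Z),\qquad\ZZ_{\theta J}=(\Z+\theta\Z)^{2n}.$$
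From here on the dimension is $2n$, and the letter $d$ denotes a matrix entry. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\GL_2(\Z)$ we write $\gamma\theta=(a\theta+b)/(c\theta+d)$.

\begin{lemma}\label{heisenberg}
Let $\gamma\in\GL_2(\Z)$, and let $A\in\GL_{2n}(\Z)$ satisfy $A^\top JA=\ep J$ with $\ep=\pm1$. Put $\theta_1=\ep\det(\gamma)\,\gamma\theta$. There is an invertible $\RR_{\theta J}$-$\RR_{\theta_1J}$-bimodule with derivative $(c\theta+d)A$ and left dimension $|c\theta+d|^n$. If $n=1$, it carries a unitary representation of $\SL_2(\Z)$ implementing the pairs $(\af_g,\af_{AgA^{-1}})$.
\end{lemma}

\begin{proof}
The monomial isomorphism $u_x\mapsto u_{Ax}$ from $\RR_{\theta J}$ to $\RR_{\ep\theta J}$ settles the case $\gamma=1$. Composing with it, we may assume that $A=1$. Multiplying the first row of $\gamma$ by $\det\gamma$, we may assume that $\gamma\in\SL_2(\Z)$. By taking tensor powers we may assume that $n=1$. The factor $c\theta+d$ is multiplicative under composition of fractional linear maps, and so are derivatives and dimensions under relative tensor products. It therefore suffices to treat $\left(\begin{smallmatrix}1&\pm1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

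For the first two matrices use $u_x\mapsto(-1)^{x_1+x_2+x_1x_2}u_x$. This is an isomorphism $\RR_\theta\to\RR_{\theta\pm1}$. It is equivariant, because the sign equals $1$ exactly on $2\Z^2$.

For the last matrix, first let $\theta>0$. Let $W_v$, $v\in\R^2$, be the Weyl operators on $L^2(\R)$, with $W_vW_{v'}=e(\frac12\la Jv,v'\ra)W_{v+v'}$. Define
$$u_x\,\xi=W_{\sqrt\theta\,x}\,\xi,\qquad\xi\,u'_x=W_{x/\sqrt\theta}\,\xi.$$
By \cite{R1}, this makes $L^2(\R)$ an invertible $\RR_\theta$-$\RR_{-1/\theta}$-bimodule. Its left dimension is the covolume $\theta$ of the lattice $\sqrt\theta\,\Z^2$. If $Jv=\sqrt\theta\,y$, then $W_v$ implements $(\bt_{\theta y},\bt'_y)$, so the derivative is $\theta$. By the Stone--von Neumann theorem, for $g\in\SL_2(\Z)$ there is a unitary $\pi(g)$, unique up to a scalar, with $\pi(g)W_v\pi(g)^*=W_{gv}$. The presentation $\SL_2(\Z)=\la s,u\mid s^4=1,\ u^3=s^2\ra$ shows that the scalars can be chosen to make $\pi$ a representation.

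For $\theta<0$, take the conjugate of the bimodule just constructed for $-1/\theta$, and compose it with the flip $u_x\mapsto u_{-x}$.
\end{proof}

\begin{lemma}\label{identity}
An invertible $\RR_{\theta J}$-$\RR_{\theta'J}$-bimodule $H$ whose derivative is the identity is given by an isomorphism $u_x\mapsto\chi(x)u'_x$. In particular, $H$ has dimension one and $\theta-\theta'\in\Z$.
\end{lemma}

\begin{proof}
In Lemma~\ref{derivative}(2), $T_y$ is scalar for $y\in\Z^{2n}$. This forces $\kappa=0$. After multiplication by a character, $T$ becomes a representation of $\R^{2n}/\Z^{2n}$. Let $H=\bigoplus_xH_x$ be its weight decomposition. Then $H_x=u_xH_0=H_0u'_x$, so both dimensions of $H$ equal $\dim H_0$. They are reciprocal, so $H_0=\C\xi_0$. Thus $u_x\xi_0=\chi(x)\xi_0u'_x$, which gives the isomorphism. Comparing commutation relations shows that $\theta-\theta'\in\Z$.
\end{proof}

\begin{prop}\label{normal form}
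Let $\Gamma,\Gamma'\subset\Sp_{2n}(\Z)$ be Zariski dense, and let $\psi:\Gamma\to\Gamma'$ be an isomorphism. Let $H$ be an invertible $\RR_{\theta J}$-$\RR_{\theta'J}$-bimodule of left dimension $t$, preserved by all pairs $(\af_g,\af'_{\psi(g)})$. Then there are $\gamma\in\GL_2(\Z)$ and $A\in\GL_{2n}(\Z)$ such that $H$ has derivative $(c\theta+d)A$, and
$$A^\top JA=\det(\gamma)J,\qquad\psi(g)=AgA^{-1},\qquad\theta'=\gamma\theta,\qquad t=|c\theta+d|^n.$$
If $t=1$, then $\theta'\equiv\det(\gamma)\theta$ modulo $\Z$, and $H$ is given by a monomial isomorphism.
\end{prop}

\begin{proof}
Let $L$ be the derivative from Theorem~\ref{C-star}. The equations $Xg=\psi(g)X$ have integer coefficients. Their real solutions are the multiples of $L$, because the commutant of $\Gamma$ is $\R$. So $L=sA$, where $s\in\R$ and $A$ is an integer matrix with coprime entries.

Put $\mathfrak a=\Z+\theta\Z$ and $\mathfrak a'=\Z+\theta'\Z$, and let $1=m_1,\dots,m_{2n}$ be the elementary divisors of $A$. Theorem~\ref{C-star}(1) gives $sm_j\mathfrak a'=\mathfrak a$ for all $j$. Hence every $m_j$ is $1$, so $A\in\GL_{2n}(\Z)$ and $s\mathfrak a'=\mathfrak a$. The last equality means that $s=c\theta+d$ and $s\theta'=a\theta+b$ for some $\gamma\in\GL_2(\Z)$. The form $A^\top JA$ is $\Gamma$-invariant and unimodular, so it is $\ep J$ with $\ep=\pm1$.

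Let $K$ be the bimodule of Lemma~\ref{heisenberg} for $\gamma$ and $A$. Then $\overline K\otimes H$ has the identity as its derivative, and has left dimension $t|s|^{-n}$. By Lemma~\ref{identity}, $t=|s|^n$ and $\ep\det(\gamma)\theta'-\theta'\in\Z$. As $\theta'$ is irrational, $\ep=\det\gamma$.

If $t=1$, then $c=0$ and $d=\pm1$, which gives the congruence. Moreover $L=\pm A$ is then the derivative of a monomial isomorphism. Composing $H$ with its inverse and using Lemma~\ref{identity}, we see that $H$ is monomial.
\end{proof}

\begin{thm}\label{symplectic}
Let $n\ge2$. The canonical actions of $\Sp_{2n}(\Z)$ on $\RR_\theta^{\otimes n}$ and $\RR_{\theta'}^{\otimes n}$ are outer conjugate if and only if $\theta'\equiv\pm\theta$ modulo $2\Z$.
\end{thm}

\begin{proof}
The relation (\ref{relation}) depends only on $\theta$ modulo $2\Z$, and a matrix $A$ with $A^\top JA=-J$ changes the sign of $\theta$. This proves sufficiency.

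Conversely, by Proposition~\ref{normal form}, an outer conjugacy may be taken to be monomial. Composing with some $u_x\mapsto u_{Ax}$, and possibly changing the sign of $\theta'$, we may assume that it is $u_x\mapsto\chi(x)u'_x$, that $\psi=\id$, and that $\theta'-\theta\in\Z$. Suppose that $\theta'-\theta$ is odd. Then
$$\chi(x+z)=(-1)^{\la Jx,z\ra}\chi(x)\chi(z).$$
For every $g$, the automorphism which multiplies $u_x$ by $\chi(gx)/\chi(x)$ is inner. By Lemma~\ref{inner}, these quotients lie in the group $C=e(\theta\Z)$.

Let $v\in\Z^{2n}$ be primitive. Choose $x$ with $\la Jv,x\ra=1$, and let $g$ be the transvection $z\mapsto z+\la Jv,z\ra v$. Then $\chi(gx)/\chi(x)=-\chi(v)$, so $\chi(v)\in-C$. Now take basis vectors $v_1,v_2$ from different blocks of $J$. The number $\chi(v_1+v_2)=\chi(v_1)\chi(v_2)$ lies in both $-C$ and $C$. This is impossible, since $-1\notin C$.
\end{proof}

\section{Crossed products of two dimensional simple tori}

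\noindent
In this section $\theta,\theta'$ are irrational, and $\Gamma,\Gamma'$ are non-amenable subgroups of $\SL_2(\Z)$.

\begin{thm}\label{classification}
For $t>0$, we have $M(\theta',\Gamma')\cong M(\theta,\Gamma)^t$ if and only if there are $A,\gamma\in\GL_2(\Z)$ with
$$\det A=\det\gamma,\qquad\Gamma'=A\Gamma A^{-1},\qquad\theta'=\gamma\theta,\qquad t=|c\theta+d|.$$
\end{thm}

\begin{proof}
Both groups are large and have the Haagerup property. Also $A^\top JA=\det(A)J$ for $2\times2$ matrices. Necessity therefore follows from Propositions~\ref{from factors} and \ref{normal form}. Sufficiency follows from Lemmas~\ref{heisenberg} and \ref{crossed}.
\end{proof}

\begin{cor}\label{popa}
$M(\theta,\Gamma)\cong M(\theta',\Gamma')$ if and only if there is $A\in\GL_2(\Z)$ with $\Gamma'=A\Gamma A^{-1}$ and $\theta'\equiv\det(A)\theta$ modulo $\Z$. In particular, for each $\Gamma$, the factors $M(\theta,\Gamma)$ with $\theta\in(0,1/2)$ are pairwise non-isomorphic, and the corresponding actions are pairwise not cocycle conjugate.
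\end{cor}

\begin{proof}
The condition $|c\theta+d|=1$ holds exactly when $c=0$. Cocycle conjugate actions have isomorphic crossed products.
\end{proof}

Recall that the fundamental group of a II$_1$ factor $M$ is $\mathcal F(M)=\{t>0:M^t\cong M\}$. For quadratic $\theta$, the ring $\mathcal O_\theta=\{s\in\R:s(\Z+\theta\Z)\subset\Z+\theta\Z\}$ is an order in $\mathbb Q(\theta)$.

\begin{cor}\label{fundamental}
If $\theta$ is not quadratic, then $\mathcal F(M(\theta,\Gamma))$ is trivial. If $\theta$ is quadratic, it is infinite cyclic. It then consists of all positive units of $\mathcal O_\theta$ if $\Gamma$ is normalized by an element of $\GL_2(\Z)$ of determinant $-1$, and of the positive units of norm one otherwise.
\end{cor}

\begin{proof}
If $\gamma\theta=\theta$ and $c\neq0$, then $\theta$ is quadratic. For quadratic $\theta$, the map $\gamma\mapsto c\theta+d$ identifies the stabilizer of $\theta$ in $\GL_2(\Z)$ with the unit group of $\mathcal O_\theta$, and it carries the determinant to the norm. Apply Theorem~\ref{classification} and Dirichlet's unit theorem.
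\end{proof}

For instance, if $\theta=(1+\sqrt5)/2$, the fundamental group of $\RR_\theta\rtimes\SL_2(\Z)$ is $\{\theta^k:k\in\Z\}$.

\begin{thm}\label{out}
Every automorphism of $M=M(\theta,\SL_2(\Z))$ is the product of an inner automorphism and an automorphism which fixes $\RR_\theta$ pointwise and multiplies $v_g$ by a character of $\SL_2(\Z)$. Hence $\Out(M)\cong\Z_{12}$.
\end{thm}

\begin{proof}
Let $\Phi$ be an automorphism, and let $\HH$ be $L^2(M)$ with the left action twisted by $\Phi$. Take $H\subset\HH$ and $L$ from Proposition~\ref{from factors}. Apply Proposition~\ref{normal form} with $t=1$ and $\theta'=\theta$. It gives $\det\gamma=1$ and $L\in\SL_2(\Z)$. The translate $v_gH$ has derivative $Lg^{-1}$, so we may replace $H$ by a translate and assume that $L=1$.

By Lemma~\ref{identity}, $H$ is given by a translation $\bt_y$. It is preserved by all pairs $(\af_g,\af_g)$, so $\check gy-y\in(\Z+\theta\Z)^2$ for all $g$. Taking elementary matrices, we find $y\in(\Z+\theta\Z)^2$. Thus $\bt_y$ is inner and $H\cong L^2(\RR_\theta)$.

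So there is a nonzero $\zeta\in L^2(M)$ with $\Phi(a)\zeta=\zeta a$ for all $a\in\RR_\theta$. Both $\RR_\theta$ and $\Phi(\RR_\theta)$ have trivial relative commutant, so $\zeta$ is a multiple of a unitary. After an inner perturbation, $\Phi$ therefore fixes $\RR_\theta$ pointwise. Then $\Phi(v_g)v_g^*$ commutes with $\RR_\theta$, so it is a scalar, and these scalars form a character. A nontrivial character gives an outer automorphism, since an implementing unitary would commute with $\RR_\theta$. Finally, the abelianization of $\SL_2(\Z)$ is $\Z_{12}$.
\end{proof}

\end{document}
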